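# The arithmetic volume of the moduli space of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the arithmetic self-intersection number of the Hodge line bundle on $\overline{\mathcal A}_g$ over $\mathbb Z$ for every $g$, with no undetermined term at any prime. It was previously known only for $g\le 2$. More generally, we compute all arithmetic Chern numbers of the Hodge bundle. We deduce that the essential minimum of the Faltings height on $\mathcal A_g$ is at least $\frac18g\log g-\frac32g$.

## 1. Introduction

Let $\mathcal A_g$ be the moduli stack of principally polarized abelian varieties of dimension $g$. Let $\overline{\mathcal A}_g$ be a smooth toroidal compactification over $\mathbb Z$ [FC], and put $d=g(g+1)/2$. The Hodge bundle $E$ carries the metric
$$\|\alpha\|^2=\frac{i}{2\pi}\int_A\alpha\wedge\bar\alpha\wedge\frac{\theta^{g-1}}{(g-1)!},$$
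where $\theta\in H^2(A,\mathbb Z)$ is the polarization. On $\lambda=\det E$ this induces the Petersson metric $(2\pi)^{-g}\left|\int_A\alpha\wedge\bar\alpha\right|$. The geometric volume is classical (see [vdG]):
$$V_g=\deg\lambda^d=d!\prod_{k=1}^g\frac{|\zeta(1-2k)|}{2\,(2k-1)!!}.$$

The metric is singular along the boundary, but arithmetic Chern numbers are defined by the theory of Burgos, Kramer and Kühn [BKK1, BKK2]. The *arithmetic volume* is
$$\widehat{\mathrm{vol}}(\overline{\mathcal A}_g)=\widehat{\deg}\ \hat c_1(\bar\lambda)^{d+1}.$$
Conjectures of Kramer, Kudla and Maillot–Rössler predict a formula for it in terms of $\zeta'/\zeta$ at negative odd integers; see [JvP, §1.1].

### Previous results

Kühn [Kü] computed the arithmetic volume for $g=1$. Jung and von Pippich [JvP] computed it for $g=2$, up to rational multiples of $\log2$ and $\log 3$. Hörmann's work on orthogonal Shimura varieties [Hö] also applies to $g=2$. Bruinier–Howard [BH] and Guo [Gu] treat unitary groups of signature $(n-1,1)$. These computations use special divisors, which are not available on $\mathcal A_g$ for $g\ge3$. Feng, Yun and Zhang [FYZ] prove a function field analogue for general groups, and survey the number field case in their §1.2.

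For abelian schemes *without degeneration*, Köhler [Kö] and Maillot–Rössler [MR1, MR2] computed the even part of $\widehat{\mathrm{ch}}(\bar E)$ after inverting a prime. Maillot and Rössler conjectured the extension to semi-abelian schemes [MR1, Conjecture 2.1]. Köhler posed the problem of an arithmetic Hirzebruch–Mumford proportionality principle on the compactification.

### New results

Put
$$\mathcal H_j=\sum_{i=1}^j\frac1i,\qquad \kappa_k=\frac{\zeta'(1-2k)}{\zeta(1-2k)}+\frac12\mathcal H_{2k-1}.$$
Let $s_j=x_1^j+\dots+x_g^j$. The ring
$$\mathcal R_g=\mathbb Q[x_1,\dots,x_g]^{S_g}/(s_2,s_4,\dots,s_{2g})$$
is the cohomology ring of the Lagrangian Grassmannian. Its top degree is $d$, and that part is spanned by $s_1^d$. For $F$ of degree $d$, define $[F]\in\mathbb Q$ by $F=[F]s_1^d$ in $\mathcal R_g$.

**Theorem A.** *Let $P$ be a homogeneous symmetric polynomial of degree $d+1$, and write $P=\sum_{k=1}^gs_{2k}Q_k$. Then on $\overline{\mathcal A}_g$,*
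$$\widehat{\deg}\ \hat P(\bar E)=-V_g\sum_{k=1}^g k\,[s_{2k-1}Q_k]\,\kappa_k .$$
*In particular,*
$$\widehat{\mathrm{vol}}(\overline{\mathcal A}_g)=-V_g\sum_{k=1}^gw_k\kappa_k,\qquad 
w_k=\frac1{\chi^\rho(1)}\sum_{j=0}^{k-1}(-1)^j\chi^{\rho+2(k-j,1^j)}(\tau_k).$$
*Here $\rho=(g,g-1,\dots,1)$, the $\chi^\mu$ are the irreducible characters of symmetric groups, and $\tau_k\in S_{d+2k}$ is a $(2k-1)$-cycle.*

| $g$ | $1/V_g$ | $w_1,\dots,w_g$ |
|---|---|---|
| 1 | 24 | $1$ |
| 2 | 2880 | $2,\ 2$ |
| 3 | 181440 | $4,\ 5/2,\ 4$ |
| 4 | 1814400 | $22/3,\ 19/6,\ 14/3,\ 41/6$ |

The first two rows agree with [Kü] and [JvP], after allowing for the factor $\frac12$ by which the stack counts the automorphism $-1$. The first new case is
$$\widehat{\mathrm{vol}}(\overline{\mathcal A}_3)=-\frac1{181440}\left(4\frac{\zeta'(-1)}{\zeta(-1)}+\frac52\frac{\zeta'(-3)}{\zeta(-3)}+4\frac{\zeta'(-5)}{\zeta(-5)}+\frac{1063}{120}\right).$$

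Theorem A follows from a statement about degenerating families $T\to\overline{\mathcal A}_g$, defined precisely in §2. Set
$$\delta_k(T)=\widehat{\mathrm{ch}}_{2k}(\bar E)+\kappa_k\,a\big(\mathrm{ch}_{2k-1}(\bar E)\big).$$

**Theorem B.** *Let $T$ be a family over $\mathbb Z$ and let $k\ge1$.*

1. *We have $\widehat{\deg}(\delta_k(T)\cdot x)=0$ for every arithmetic class $x$ of complementary degree.*
2. *The class $\delta_k(T)$ vanishes in the rational arithmetic Chow group of $T_{\mathbb Q}$.*

For these families and the trivial character, this proves the Maillot–Rössler identity exactly over $\mathbb Q$ and up to numerical equivalence over $\mathbb Z$. We do not prove it up to rational equivalence over $\mathbb Z$, and we do not treat other characters.

Let $h_{\rm Fal}$ be the stable Faltings height, normalized by $\bar\lambda$. Bost's bound $h_{\rm Fal}\ge-\frac g2\log2\pi$ holds for every abelian variety. Generically the growth is faster than linear.

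**Theorem C.** *The points of $\mathcal A_g(\overline{\mathbb Q})$ with $h_{\rm Fal}\le\frac18g\log g-\frac32g$ are not Zariski dense.*

### Method

The argument resembles Purohit's work on successive minima of cusp forms [Pu], which builds on Chinburg–Guignard–Soulé [CGS]. There, a theorem for nonsingular metrics is transferred to the Petersson metric through auxiliary problems in which the cusp divisor $D$ is replaced by $D/L$. The loss is $O(1/L)$, by a purely geometric count. Different levels are compared by traces along finite covers.

We produce the divisor $D/L$ by an isogeny. Gluing our family to a constant abelian variety along the $L$-torsion maps a cover of $T$ into a fixed, much larger Siegel variety. This preserves $\delta_k$, but divides the order of contact with the boundary by $L$. After taking the normalized trace, the boundary contributes $O(1/L)$. The interior contribution lies in stable cohomology. It is therefore detected on complete subvarieties, where the nonsingular theorem applies.

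## 2. Flat classes

All Chow groups, arithmetic or not, are tensored with $\mathbb Q$. Subscripts on Chow groups denote absolute dimension.

Let $R$ be $\mathbb Z$ or $\mathbb Z[1/\ell]$. An *$R$-variety* is an integral regular scheme, projective and flat over $R$. A *family over $R$* is an $R$-variety $T$ with a morphism to some $\overline{\mathcal A}_g$, such that the reduced preimage $D\subset T_{\mathbb Q}$ of the boundary is a simple normal crossings divisor, possibly empty.

By Chow's lemma and de Jong's theorem [dJ, Theorem 8.2], there is a family over $\mathbb Z$ that is surjective and generically finite over $\overline{\mathcal A}_g$. Intersection numbers on the stack are those on such a family divided by its degree.

The Hodge metric is log-singular at neat level [BKK1, §6]. The growth conditions are stable under pullback and insensitive to the coverings $z_i\mapsto z_i^n$ of boundary coordinates. So the metric is log-singular on every family. We obtain functorial characteristic classes in the ring $\widehat{CH}^*(T,D)$ built from log-log forms [BKK1]. We use the Gillet–Soulé normalization, so $\widehat{\deg}\,a(\eta)=\frac12\int_{T(\mathbb C)}\eta$.

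Call an arithmetic class *flat* if its curvature form is zero. Log-log forms compute the usual Deligne cohomology [BKK1, §§2–3]. By the exact sequences of [BKK2, §4] and the five lemma, the group of flat classes is therefore the same as in the Gillet–Soulé theory. It fits into an exact sequence
$$CH^{r+1,r}(T)\xrightarrow{\rm reg}H^{r,r}(T_{\mathbb R})\xrightarrow{\ a\ }\widehat{CH}^{r+1}(T)_{\rm flat}\longrightarrow CH^{r+1}(T).\tag{1}$$
Here $H^{r,r}(T_{\mathbb R})$ consists of the real $(r,r)$-classes on which complex conjugation of $T(\mathbb C)$ acts by $(-1)^r$. The same sequence holds for $T_{\mathbb Q}$. The regulator commutes with proper pushforward.

For a flat class $x$ of codimension $r+1$ and $z\in CH_{r+1}(T)$, put
$$\langle x,z\rangle=\widehat{\deg}(x\cdot\hat z),$$
where $\hat z$ is any arithmetic lift of $z$. The lift is irrelevant, because $x\cdot a(\eta)=0$. The pairing takes values in $\mathbb R$ if $R=\mathbb Z$, and in $\mathbb R/\mathbb Q\log\ell$ if $R=\mathbb Z[1/\ell]$. It is the height pairing of [BGS, §2.3], and satisfies
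$$\langle f^*x,z\rangle=\langle x,f_*z\rangle.\tag{2}$$

The invariant forms $\mathrm{ch}_{2k}(\bar E)$ vanish on Siegel space for $k\geq1$. Hence $\delta_k(T)$ is flat.

**Notation for §§3–6.** Fix $k$, and write $r=2k-1$ and $\delta=\delta_k$. Let $(\ell,n)$ be $(2,4)$ or $(3,3)$, and put $\mathcal O=\mathbb Z[1/\ell,\mu_n]$. The fraction field of $\mathcal O$ is imaginary quadratic.

Over $\mathbb Z[1/\ell]$ we have $a(\log\ell)=0$. Thus multiplying a metric by a power of $\ell$ does not change its arithmetic characteristic classes.

## 3. The nonsingular case

The following result is due to Köhler and Maillot–Rössler. We recall its derivation to confirm that only $\ell$ needs to be inverted.

**Proposition 1.** *Let $Y$ be a $\mathbb Z[1/\ell]$-variety over $\mathcal O$, carrying a principally polarized abelian scheme $A$. Then $\delta(Y)=0$.*

*Proof.* Let $g$ be the relative dimension of $A$. We define a polarized abelian scheme $\pi:\tilde A\to Y$ with an automorphism $\gamma$ of order $\ell$.

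- For $\ell=2$, take $\tilde A=A$ and $\gamma=-1$.
- For $\ell=3$, take $\tilde A=A^2$ and $\gamma(u,v)=(-v,u-v)$, with the invariant polarization $\left(\begin{smallmatrix}2&-1\\-1&2\end{smallmatrix}\right)$.

Over $\mathcal O$ this is a $\mu_\ell$-action. Its fixed scheme is isomorphic to $A[\ell]$, which is étale of degree $\ell^{2g}$.

Give the fibres the flat Kähler metric of the polarization. The isomorphism $E^\vee\to R^1\pi_*\mathcal O_A$ defined by the principal polarization is an isometry. Indeed, if $\theta=\frac i{2\pi}\sum dz_j\wedge d\bar z_j$, it sends $\partial/\partial z_j$ to $\pm d\bar z_j$.

It follows that both $\mathrm{Lie}\,\tilde A$ and $R^1\pi_*\mathcal O_{\tilde A}$ are orthogonal sums of copies of $\bar E^\vee$, one for each eigenvalue $\xi\in\mu_\ell\setminus\{1\}$. Moreover $R^q\pi_*\mathcal O_{\tilde A}=\Lambda^qR^1\pi_*\mathcal O_{\tilde A}$. These identifications preserve metrics up to powers of $\ell$. For $\ell=3$, this uses that the eigenvectors $(1,-\xi)$ have squared length $3$ and the fibres have volume $3^g$.

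The arithmetic fixed point formula, proved by Tang [Ta] (see also [MR2]), reads
$$\widehat{\mathrm{ch}}_\gamma\big(\overline{R^\bullet\pi_*\mathcal O}\big)-a(\mathcal T_\gamma)=\pi^\gamma_*\Big(\widehat{\mathrm{ch}}_\gamma(\Lambda_{-1}\bar\Omega_\pi)^{-1}\big(1-a(R_\gamma(T_\pi))\big)\Big).$$
The torsion form $\mathcal T_\gamma$ vanishes for a torus fibration with fibrewise isolated fixed points [Kö, Theorem 2.1]. In terms of formal arithmetic Chern roots $x_i$ of $\bar E$, we get
$$\prod_{i,\xi}(1-\xi e^{x_i})(1-\xi e^{-x_i})=\ell^{2g}\big(1-a(R_\gamma(T_\pi))\big).\tag{3}$$
The formula has coefficients in $\mathbb Q(\mu_\ell)$; taking real parts gives (3) with coefficients in $\mathbb Q$.

Put $\Phi(s)=\sum_\xi\sum_{j\ge1}\xi^jj^{-s}=(\ell^{1-s}-1)\zeta(s)$. Then
$$\log\Big(\ell^{-1}\prod_\xi(1-\xi e^x)\Big)=-\sum_{j\ge1}\Phi(1-j)\frac{x^j}{j!}.$$
By the definition of Bismut's equivariant $R$-class,
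$$R_\gamma(T_\pi)=-\sum_{j\ge1}\big(2\Phi'(1-2j)+\mathcal H_{2j-1}\Phi(1-2j)\big)\,\mathrm{ch}_{2j-1}(E).$$
Divide (3) by $\ell^{2g}$ and take logarithms, using $a(R_\gamma)^2=0$. In degree $2k$ this gives
$$\widehat{\mathrm{ch}}_{2k}(\bar E)=-a\Big(\Big(\frac{\Phi'(1-2k)}{\Phi(1-2k)}+\frac12\mathcal H_{2k-1}\Big)\mathrm{ch}_{2k-1}(E)\Big).$$
At $1-2k$, the difference $\Phi'/\Phi-\zeta'/\zeta$ lies in $\mathbb Q\log\ell$, and so contributes zero. ∎

## 4. A large Siegel variety

Fix $g$, and take $G\ge\max(2g,2r+2)$. Let $U/\mathcal O$ be the Siegel variety of genus $G$ with symplectic level $n$ structure. Its relative dimension is $N=G(G+1)/2$. Let $X/\mathcal O$ be a smooth projective toroidal compactification with simple normal crossings boundary $\Delta=\sum\Delta_i$. The manifold $X(\mathbb C)$ has two components, exchanged by conjugation.

We use three known facts.

**(X1)** The bundle $\lambda$ descends to an ample $\mathbb Q$-line bundle on the minimal compactification $X^*/\mathcal O$, and $X^*\setminus U$ has codimension $G$. There is an ample class $B_X=M\lambda-\Delta^+$ on $X_{\mathbb Q}$, where $\Delta^+$ is effective and supported on $\Delta$ [FC, Chapter V].

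**(X2)** We have $\mathrm{ch}_{2k}(E)=0$ in $CH^{2k}(X_{\mathbb Q})$. Indeed, Esnault and Viehweg [EV] prove that the canonical extension of the weight one Gauss–Manin bundle has trivial rational Chern classes. That bundle is an extension of $E^\vee$ by $E$.

**(X3)** If $G$ is large in terms of $r$, then the degree $2r$ real cohomology of each component of $U(\mathbb C)$ is spanned by polynomials in the Chern classes of $E$. This is Borel's stability theorem [Bo].

Fix $G$ large enough for (X3), and put
$$K=\ker\big(H^{2r}(X(\mathbb C),\mathbb Q)\to H^{2r}(U(\mathbb C),\mathbb Q)\big).$$

**Proposition 2.**

1. *If $z\in CH_{r+1}(X)$ satisfies $\int_{z(\mathbb C)}\beta=0$ for all $\beta\in K$, then $\langle\delta(X),z\rangle=0$ in $\mathbb R/\mathbb Q\log\ell$.*
2. *On $X_{\mathbb Q}$ we have $\delta(X)=a(\beta)$ for some $\beta\in (K\otimes\mathbb R)\cap H^{r,r}(X_{\mathbb R})$.*

*Proof.* **Step 1: the pairing depends only on homology.** By (X2), the class $\mathrm{ch}_{2k}(E)$ is represented by a finite sum of cycles $W_p$ in the fibres $X_{\mathbb F_p}$, with $p\ne\ell$. By (1),
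$$\delta(X)=\sum_p(W_p,0)+a(\eta)$$
for some $\eta\in H^{r,r}(X_{\mathbb R})$. Writing $z_p$ for the restriction of $z$ to $X_{\mathbb F_p}$, we get
$$\langle\delta(X),z\rangle=\sum_p\deg(W_p\cdot z_p)\log p+\frac12\int_{z(\mathbb C)}\eta.\tag{4}$$
Since $X$ is smooth and proper over $\mathbb Z[1/\ell]$, the $\ell$-adic class of $z_p$ is the specialization of the class of $z_{\mathbb Q}$. So (4) depends only on the rational homology class of $z(\mathbb C)$.

**Step 2: complete test cycles.** The boundary $X^*\setminus U$ has absolute dimension $N-G+1$. By graded prime avoidance, choose successively $N-2r$ sections of powers of $\lambda$ on $X^*$ as follows. Each is not identically zero on any component of the preceding zero locus, nor on any component of the intersection of that locus with the boundary.

Since $N-2r\ge N-G+2$, the common zero scheme misses the boundary. It is thus a closed subscheme of $U$ that is projective over $\mathcal O$. Let $Z$ be the closure of the cycle of its generic fibre. Then $Z_{\mathbb Q}$ has dimension $2r$, and its class on $X_{\mathbb Q}$ is a positive multiple of $\lambda^{N-2r}$.

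For a symmetric polynomial $Q$ of degree $r$, put $y_Q=Q(E)\cap Z$. By de Jong's theorem, $Z$ is a rational combination of pushforwards of $\mathbb Z[1/\ell]$-varieties mapping to $U$. Proposition 1 and (2) therefore give
$$\langle\delta(X),y_Q\rangle=0.\tag{5}$$
The cycle $y_Q$ is supported in $U$, so it annihilates $K$.

The pairing $(P,Q)\mapsto\int_{y_Q(\mathbb C)}P(E)$ is a nonzero multiple of $[PQs_1^{N-2r}]$, computed in $\mathcal R_G$. By hard Lefschetz for the Lagrangian Grassmannian, it is nondegenerate on the degree $r$ part $\mathcal R_G^r$.

**Step 3: proof of (1).** Choose $Q$ so that $z-y_Q$ has degree zero against every $P(E)$ with $P\in\mathcal R_G^r$. The two components of $X(\mathbb C)$ contribute equally to such a degree, so it vanishes on each. The cycle $z-y_Q$ also annihilates $K$. By (X3) it is homologically trivial. Now apply Step 1 and (5).

**Step 4: proof of (2).** By (X3) and conjugation symmetry, we can write $\eta=P(E)+\beta$ with $P\in\mathcal R_G^r\otimes\mathbb R$ and $\beta\in K\otimes\mathbb R$. Equations (4) and (5) show that
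$$\int_{y_Q(\mathbb C)}P(E)\in\sum_p\mathbb Q\log p$$
for every rational $Q$. By nondegeneracy, the coefficients of $P$ in a rational basis lie in $\sum_p\mathbb Q\log p$. Over $\mathbb Q$ every $a(\log p)$ is zero, so $a(P(E))=0$. The cycles $W_p$ also disappear over $\mathbb Q$. ∎

## 5. Dividing the cusp by $L$

Let $T\to\overline{\mathcal A}_g$ be a family over $\mathbb Z[1/\ell]$, with boundary $D$.

**Proposition 3.** *There is a constant $C$ with the following property. For every power $L$ of $\ell$, there are a family $T_L$, an alteration $f_L:T_L\to T$, and a morphism $\varphi_L:T_L\to X$ sending the generic point into $U$, such that*
$$f_L^*\delta(T)=\varphi_L^*\delta(X).\tag{6}$$
*Moreover, on the generic fibre,*
$$\varphi_L^*\lambda\simeq f_L^*\lambda,\qquad \varphi_L^*\Delta\le\frac CL\,f_L^*D.\tag{7}$$

*Proof.* **Construction.** Fix an elliptic curve $J$ over $\mathbb Z[1/\ell]$. We may take $y^2=x^3-x$ for $\ell=2$, and $y^2+y=x^3$ for $\ell=3$.

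Let $A$ be the abelian variety over the function field of $T$. Over a finite extension, choose an isomorphism $\psi:A[L]\to J^g[L]$ that inverts the Weil pairing. Its graph is maximal isotropic in $(A\times J^g)[L]$. The quotient by the graph therefore has a principal polarization whose pullback is $L$ times the product polarization. This is the classical gluing construction, used for elliptic curves by Frey and Kani [FK]. Put
$$A'=\big((A\times J^g)/\mathrm{graph}(\psi)\big)\times J^{G-2g}.$$

After a further finite extension, $A'$ has a level $n$ structure. We thus get a point of $T\times X$ over this field. Normalize its closure in the field, and apply de Jong's theorem. This gives $T_L$, $f_L$ and $\varphi_L$.

**Proof of (6).** Over a normal noetherian base, homomorphisms of semi-abelian schemes extend uniquely from a dense open set [FC, I.2.7]. Apply this to the isogeny $A\times J^{G-g}\to A'$, and to the reverse isogeny whose composite with it is $L$.

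Since $L$ is invertible, we get an isomorphism of vector bundles on all of $T_L$:
$$\varphi_L^*E\simeq f_L^*E\oplus E_J^{\oplus(G-g)}.$$
The sum is orthogonal, and the metric on each summand is changed only by a power of $L$. The line bundle $\bar E_J$ comes from $\mathrm{Spec}\,\mathbb Z[1/\ell]$, so it contributes nothing to $\widehat{\mathrm{ch}}_{2k}$ or $\mathrm{ch}_{2k-1}$. This proves (6) and the first part of (7).

**The boundary estimate.** Consider a family of principally polarized abelian varieties over a punctured disc, with semi-abelian reduction. Let $\Lambda$ be the first homology of a fibre, with its symplectic form, and let $\mathsf N$ be the logarithm of the monodromy. With the appropriate sign convention, $b(x)=\langle x,\mathsf Nx\rangle$ is a positive semidefinite, integer-valued quadratic form on $\Lambda$. Define
$$t(b)=\min\Big\{\sum_jb(e_j)\ :\ \text{the } e_j\text{ generate }\Lambda\Big\}.$$

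Take a disc transverse to a prime divisor of $T_L(\mathbb C)$ at a general point. Let $(\Lambda,b)$ and $(\Lambda',b')$ belong to $A$ and $A'$ over this disc. We claim that
$$\mathrm{ord}(\varphi_L^*\Delta)\ \le\ t(b')\ \le\ \frac{t(b)}L\ \le\ \frac CL\,\mathrm{ord}(f_L^*D).\tag{8}$$

For the first inequality, let $a_i'$ be the orders of contact of the disc with the local branches of $\Delta$. Then $b'=\sum a_i'b_i'$, where $b_i'$ is the monodromy form of the $i$-th branch. Each $b_i'$ is nonzero, since toroidal boundary divisors have nontrivial monodromy. Being integral and semidefinite, it has sum at least $1$ on any generating set. Hence $t(b')\ge\sum a_i'$.

For the second, identify $\Lambda'_{\mathbb Q}$ with $\Lambda_{\mathbb Q}\oplus H_1(J^{G-g},\mathbb Q)$, and let $\mathrm{pr}$ be the first projection. By construction,
$$\mathrm{pr}(\Lambda')=L^{-1}\Lambda,\qquad b'(x)=L\,b(\mathrm{pr}\,x).$$
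If the $e_j$ generate $\Lambda$, then $\Lambda'$ is generated by lifts of the $e_j/L$ together with elements of $\ker\mathrm{pr}$. On these generators $b'$ takes the values $b(e_j)/L$ and $0$.

For the third, cover $T(\mathbb C)$ by finitely many polydiscs adapted to $D$. In a polydisc containing the image of the centre of our disc, $b$ is isomorphic to $\sum a_ib_i$. Here $\sum a_i=\mathrm{ord}(f_L^*D)$, and the $b_i$ are fixed forms on a fixed lattice. Evaluating on a fixed basis gives $t(b)\le C\sum a_i$, with $C$ depending only on $T$.

This proves (8), and hence (7). ∎

## 6. Proof of Theorem B

Let $T$ be a family over $\mathbb Z$, and put $m=\dim T_{\mathbb Q}$. We may assume $m\ge r$, since otherwise the group containing $\delta(T)$ is zero. Apply Proposition 3 to $T[1/\ell]$, and define the normalized traces
$$v_L=\frac1{\deg f_L}f_{L*}\varphi_L^*:H^{2r}(X(\mathbb C),\mathbb Q)\to H^{2r}(T(\mathbb C),\mathbb Q).$$

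**Lemma 4.** *For every $\beta\in K$ we have $v_L(\beta)=O(1/L)$.*

*Proof.* By [De, Corollaire 8.2.8], $K$ is spanned by Gysin images of classes on the $\Delta_i$. So assume that $\beta$ is the image of the class of a smooth closed form $\beta_i$ on $\Delta_i(\mathbb C)$. For a smooth closed form $\alpha$ of degree $2m-2r$ on $T(\mathbb C)$, we have
$$\int_{T(\mathbb C)} v_L(\beta)\wedge\alpha=\frac1{\deg f_L}\int_{\varphi_L^*\Delta_i}\varphi_L^*\beta_i\wedge f_L^*\alpha.$$

Choose an ample class $B$ on $T_{\mathbb Q}$ such that $B-D$ and $B-M\lambda$ are ample. The last integrand is pulled back from a fixed smooth form on the compact manifold $\Delta_i(\mathbb C)\times T(\mathbb C)$. On complex subspaces of dimension $m-1$, that form is bounded by a constant times the $(m-1)$-st power of a Kähler form in the class $B_X+B$. So the integral is bounded in absolute value by a constant, independent of $L$, times
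$$\varphi_L^*\Delta\cdot(\varphi_L^*B_X+f_L^*B)^{m-1}.$$

The classes $\varphi_L^*B_X$ and $f_L^*B$ are nef. By (X1) and (7), the difference
$$f_L^*B-\varphi_L^*B_X=f_L^*(B-M\lambda)+\varphi_L^*\Delta^+$$
is a sum of a nef class and an effective class. Using (7), and then replacing one factor at a time, we bound the intersection number by
$$\frac CL\,f_L^*B\cdot(2f_L^*B)^{m-1}=\frac{2^{m-1}C\,(B^m)}{L}\deg f_L.$$
Poincaré duality on $T(\mathbb C)$ completes the proof. ∎

We now turn this estimate into an exact identity. The maps $v_L|_K$ are rational points of a fixed finite-dimensional vector space, and they tend to $0$. Their real affine span is closed, so it contains $0$. A rational linear system with a real solution has a rational solution. Hence there are rational numbers $c_L$, almost all zero, with
$$\sum_Lc_L=1,\qquad\sum_Lc_Lv_L|_K=0.\tag{9}$$

*Proof of part 1.* Let $z\in CH_{r+1}(T)$, and put
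$$z'=\sum_L\frac{c_L}{\deg f_L}\,\varphi_{L*}f_L^*z\in CH_{r+1}(X).$$
By (9), $z'$ annihilates $K$. We have $f_{L*}f_L^*z=(\deg f_L)z$ on $T[1/\ell]$. So (2), (6) and Proposition 2 give
$$\langle\delta(T),z\rangle=\sum_L\frac{c_L}{\deg f_L}\langle f_L^*\delta(T),f_L^*z\rangle=\langle\delta(X),z'\rangle=0$$
in $\mathbb R/\mathbb Q\log\ell$. This holds for both $\ell=2$ and $\ell=3$. The real number $\langle\delta(T),z\rangle$ therefore lies in $\mathbb Q\log2\cap\mathbb Q\log3=0$.

*Proof of part 2.* Work over $\mathbb Q$, with either value of $\ell$. By (X2) and (6), the cycle class underlying $\delta(T)$ vanishes after pullback by $f_L$. It therefore vanishes, and $\delta(T)=a(\eta_T)$ by (1).

Write $\delta(X)=a(\beta)$ as in Proposition 2. By (6) and (1), the class $f_L^*\eta_T-\varphi_L^*\beta$ lies in the image of the regulator. Pushing forward, the same holds for $\eta_T-v_L(\beta)$. The image of the regulator is a $\mathbb Q$-vector space, so by (9) it contains $\eta_T$. Thus $\delta(T)=0$. ∎

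## 7. Proof of Theorem A, and the weights

Take a family $T$ over $\mathbb Z$ that is surjective and generically finite over $\overline{\mathcal A}_g$. Since $s_j=j!\,\mathrm{ch}_j$, Theorem B gives
$$\widehat{\deg}\big(\hat s_{2k}(\bar E)\,\hat Q_k(\bar E)\big)=-k\kappa_k\int_{T(\mathbb C)}(s_{2k-1}Q_k)(E).$$
The even power sums of $E$ vanish in cohomology. So the integral equals $[s_{2k-1}Q_k]\,V_g\deg(T/\overline{\mathcal A}_g)$. Summing over $k$ proves the first formula of Theorem A.

Now write $s_1^{d+1}=\sum s_{2k}Q_k$, and define $w_k=k[s_{2k-1}Q_k]$. Up to normalization, these are the type C eigenweights of [FYZ]. Character formulas for eigenweights appear in [Fe], and descriptions through the dual group in [WW]. We include proofs of the formulas we need.

For a symmetric polynomial $F$, put
$$I(F)(t)=\sum_{\epsilon\in\{\pm1\}^g}\frac{F(\epsilon_1t_1,\dots,\epsilon_gt_g)}{\prod_{i\le j}(\epsilon_it_i+\epsilon_jt_j)}.$$
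For a Schur polynomial $S_\mu$, the bialternant formula gives
$$\frac{S_\mu(x)}{\prod_{i\le j}(x_i+x_j)}=\frac{\det\big(x_i^{\mu_j+g-j-1}\big)}{2^g\prod_{i<j}(x_i^2-x_j^2)}.$$
Summing over signs yields a formula of Pragacz and Ratajski: $I(S_\mu)=S_\nu(t_1^2,\dots,t_g^2)$ if $\mu=\rho+2\nu$ for a partition $\nu$, and $I(S_\mu)=0$ otherwise. In particular $I(s_1^d)=\chi^\rho(1)$.

The map $I$ lowers degrees by $d$ and is linear over $\mathbb Q[s_2,\dots,s_{2g}]$. Therefore
$$\frac{I(s_1^{d+1}s_{2k-1})}{I(s_1^d)}=\frac{w_k}k\,s_{2k}(t)+(\text{products of at least two even power sums}).\tag{10}$$
By Frobenius, $s_1^{d+1}s_{2k-1}=\sum_\mu\chi^\mu(\tau_k)S_\mu$. For $|\nu|=k\le g$, the coefficient of $s_k$ in $S_\nu$ is $(-1)^j/k$ if $\nu=(k-j,1^j)$, and zero if $\nu$ is not a hook. Comparing with (10) gives the stated formula for $w_k$. This completes the proof of Theorem A. ∎

**Lemma 5.** *We have $w_k\ge0$, and*
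$$\sum_kw_k=\frac{(d+1)g}2,\qquad\sum_kk\,w_k=\frac{(d+1)g(g+1)}4.$$

*Proof.* For the first sum, apply $\sum_i\partial/\partial x_i$ to $s_1^{d+1}=\sum s_{2k}Q_k$, and reduce to $\mathcal R_g$.

For the other claims, let $\mathfrak g=\mathfrak{so}_{2g+1}$, with the form $(x,y)=\frac12\mathrm{tr}(xy)$. Regard $t$ as the Cartan element with eigenvalues $0,\pm t_i$. Let $e$ be the sum of the simple root vectors, and let $\sigma$ be the spin representation. Write $\langle\Xi\rangle$ for the matrix coefficient of an operator $\Xi$ from the lowest weight vector $v^-$ to the highest weight vector.

By localization, $2^gI$ is equivariant integration on the minuscule variety $OG(g,2g+1)$. By the equivariant Chevalley formula, multiplication by $\frac12s_1$ in the Schubert basis is $\sigma(x)$, where $x=e+t$. For generic $t$, the element $x$ is conjugate to $t$, and $\sigma(x)$ has simple spectrum. Comparing eigenvalues shows that multiplication by $\frac12s_{2k-1}$ is $\sigma(x^{2k-1})$. Thus (10) becomes
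$$4\,\frac{\langle\sigma(x)^{d+1}\sigma(x^{2k-1})\rangle}{\langle\sigma(e)^d\rangle}=\frac{w_k}{2k}\mathrm{tr}(x^{2k})+(\text{products of at least two traces}).\tag{11}$$
Both sides are invariant under the lower unipotent group. By Kostant [Ko, §1], the conjugates of the elements $e+t$ under this group fill $e+\mathfrak b^-$. So (11) holds on all of $e+\mathfrak b^-$.

Under the principal $\mathfrak{sl}_2$ we have $\mathfrak g=\bigoplus_{k=1}^g\mathfrak g_k$. Here $\mathfrak g_k$ is irreducible of dimension $4k-1$, with highest weight vector $e^{2k-1}$. Let $y$ be its lowest weight vector. Let $\Pi$ be the $\mathfrak{sl}_2$-equivariant projection of the spin representation onto the span of the vectors $\sigma(e)^iv^-$, for $0\le i\le d$.

Differentiate (11) at $e$ in the direction $y$. Since $\sigma(e)^{d+1}=0$, we obtain
$$w_k\,(y,e^{2k-1})=2\sum_{i=0}^d\frac{\langle\sigma(e)^i\sigma(y)\sigma(e^{2k-1})\sigma(e)^{d-i}\rangle}{\langle\sigma(e)^d\rangle}=2\,\mathrm{tr}\big(\Pi\,\sigma(y)\sigma(e^{2k-1})\big).$$
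An invariant bilinear form on $\mathfrak g_k$ is unique up to a scalar. Hence
$$w_k\,(u,u')=2\,\mathrm{tr}\big(\Pi\,\sigma(u)\sigma(u')\big)\qquad(u,u'\in\mathfrak g_k).\tag{12}$$

Take $u=u'\ne0$ in a compact real form compatible with the principal $\mathfrak{sl}_2$. Then $\Pi$ is an orthogonal projection, $\sigma(u)$ is skew-hermitian, and $(u,u)<0$. So $w_k\ge0$.

Finally, sum (12) over dual bases of all the $\mathfrak g_k$. The Casimir operator acts on the spin representation by $g^2/2+g/4$. This gives
$$\sum_k(4k-1)w_k=(d+1)(g^2+g/2),$$
and the second sum follows from the first. ∎

## 8. Proof of Theorem C

Put $\mu_g=\widehat{\mathrm{vol}}(\overline{\mathcal A}_g)/((d+1)V_g)$. Let $\gamma_0$ be Euler's constant. The functional equation of $\zeta$ and the bound $|\zeta'(2k)/\zeta(2k)|<0.57$ give
$$-\kappa_k=\tfrac12\mathcal H_{2k-1}-\gamma_0-\log2\pi+\frac{\zeta'(2k)}{\zeta(2k)}>\tfrac12\log(2k)-3.$$
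By concavity, $\log(2k)\ge(k/g)\log g$ for $1\le k\le g$. Theorem A and Lemma 5 now give
$$\mu_g>\frac{g+1}8\log g-\frac32g.$$

It remains to show that, for $c<\mu_g$, the points with $h_{\rm Fal}\le c$ are not Zariski dense. This is Zhang's inequality for a singular metric. As in [Pu], we absorb the singularity into a small multiple of the boundary.

Take $T$ as in §7. The bundle $\lambda$ is semiample on $T$ and big on $T_{\mathbb Q}$. Choose a smooth semipositive metric $\|\cdot\|_0$ on it, with height $h_0$. Give the pullback of the boundary divisor a smooth metric for which its canonical section $s$ satisfies $\|s\|<1/10$. Call the resulting height $h_\partial$. All heights below are evaluated at algebraic points outside $D$.

The function $u=\log(\|\cdot\|/\|\cdot\|_0)$ tends to $+\infty$ along $D$, and is $O(\log\log\|s\|^{-1})$. Since $\lambda$ is big, $h_\partial\le C_1h_0+O(1)$ outside a proper closed subset, for some $C_1>0$. The growth of $u$ gives $h_0\le h_{\rm Fal}+h_\partial/(2C_1)+O(1)$. So, outside that subset,
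$$h_\partial\le2C_1h_{\rm Fal}+C_2.\tag{13}$$

For $j\ge1$, choose a smooth, concave, nondecreasing function $\chi_j$ that equals the identity on $(-\infty,j]$ and is constant on $[j+1,\infty)$. The metric $e^{\chi_j(u)}\|\cdot\|_0$ is smooth and semipositive. It defines a hermitian line bundle $\bar\lambda_j$ with height $h_j$, and
$$\widehat{\deg}\,\hat c_1(\bar\lambda_j)^{d+1}-\widehat{\deg}\,\hat c_1(\bar\lambda)^{d+1}=\sum_{i=0}^d\int_{T(\mathbb C)}(u-\chi_j(u))\,c_1(\bar\lambda_j)^i\,c_1(\bar\lambda)^{d-i}\ge0.$$

Given $\varepsilon>0$, choose $j$ so large that $u-\chi_j(u)\le\varepsilon\log\|s\|^{-1}$. The finite places contribute nonnegatively to $h_\partial$, so $h_{\rm Fal}\ge h_j-\varepsilon h_\partial$.

Zhang's inequality [Zh, Theorem 5.2] bounds the essential minimum of $h_j$ below by $\widehat{\deg}\,\hat c_1(\bar\lambda_j)^{d+1}/((d+1)\deg\lambda^d)$. It extends from ample to big semiample bundles by adding a small multiple of an ample hermitian bundle. Hence $h_j\ge\mu_g-\varepsilon$ outside a proper closed subset.

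If the points with $h_{\rm Fal}\le c$ were dense, these bounds and (13) would give
$$c\ge\mu_g-\varepsilon-\varepsilon(2C_1c+C_2)$$
for every $\varepsilon>0$. This contradicts $c<\mu_g$. ∎

## References

Statement numbers in [Kö] and [MR1] refer to the arXiv versions.

- [BGS] J.-B. Bost, H. Gillet, C. Soulé, *Heights of projective varieties and positive Green forms*, J. Amer. Math. Soc. 7 (1994).
- [BH] J. H. Bruinier, B. Howard, *Arithmetic volumes of unitary Shimura varieties*, arXiv:2105.11274.
- [BKK1] J. I. Burgos Gil, J. Kramer, U. Kühn, *Arithmetic characteristic classes of automorphic vector bundles*, Doc. Math. 10 (2005).
- [BKK2] J. I. Burgos Gil, J. Kramer, U. Kühn, *Cohomological arithmetic Chow rings*, J. Inst. Math. Jussieu 6 (2007).
- [Bo] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. ÉNS 7 (1974).
- [CGS] T. Chinburg, Q. Guignard, C. Soulé, *On the slopes of the lattice of sections of Hermitian line bundles*.
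- [De] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).
- [dJ] A. J. de Jong, *Smoothness, semi-stability and alterations*, Publ. Math. IHÉS 83 (1996).
- [EV] H. Esnault, E. Viehweg, *Chern classes of Gauss–Manin bundles of weight 1 vanish*, K-Theory 26 (2002).
- [FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.
- [Fe] T. Feng, *Eigenweights for arithmetic Hirzebruch proportionality*, preprint, 2026.
- [FK] G. Frey, E. Kani, *Curves of genus 2 covering elliptic curves and an arithmetical application*, Progr. Math. 89 (1991).
- [FYZ] T. Feng, Z. Yun, W. Zhang, *Arithmetic volumes of moduli stacks of shtukas*, arXiv:2601.18557.
- [Gu] Z. Guo, *Modular heights of unitary Shimura varieties III*, arXiv:2606.19158.
- [Hö] F. Hörmann, *The geometric and arithmetic volume of Shimura varieties of orthogonal type*, arXiv:1105.5357.
- [JvP] B. Jung, A.-M. von Pippich, *The arithmetic volume of the moduli space of abelian surfaces*, arXiv:2205.11864.
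- [Ko] B. Kostant, *On Whittaker vectors and representation theory*, Invent. Math. 48 (1978).
- [Kö] K. Köhler, *A Hirzebruch proportionality principle in Arakelov geometry*, arXiv:math/0105102.
- [Kü] U. Kühn, *Generalized arithmetic intersection numbers*, J. reine angew. Math. 534 (2001).
- [MR1] V. Maillot, D. Rössler, *Conjectures sur les dérivées logarithmiques des fonctions L d'Artin aux entiers négatifs*, arXiv:math/0201234.
- [MR2] V. Maillot, D. Rössler, *Conjectures on the logarithmic derivatives of Artin L-functions II*, arXiv:1808.03068.
- [Pu] S. Purohit, *Distribution of the successive minima of the Petersson norm on cusp forms*, arXiv preprint, 2023.
- [Ta] S. Tang, *Concentration theorem and relative fixed point formula of Lefschetz type in Arakelov geometry*, J. reine angew. Math. 665 (2012).
- [vdG] G. van der Geer, *Cycles on the moduli space of abelian varieties*, in *Moduli of Curves and Abelian Varieties*, Vieweg, 1999.
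- [WW] Z. Wang, W. Wei, *Arithmetic volume of shtukas and Langlands duality*, arXiv:2604.03763.
- [Zh] S. Zhang, *Positive line bundles on arithmetic varieties*, J. Amer. Math. Soc. 8 (1995).
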